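# The cohomology of Quot schemes of a general vector bundle on a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a very stable vector bundle on a complex curve of genus at least two. Its Quot schemes are smooth and projective, and they include the varieties of maximal subbundles. In every rank and degree, we decompose their cohomology into irreducible monodromy representations and give a finite recursion for all their Hodge numbers. We deduce that they are irreducible whenever they have positive dimension, which answers a question of Oxbury and Holla. We also prove a sharp Lefschetz theorem, and show that in dimension zero the monodromy group is the full symmetric group. The main step is a complete decomposition of the direct image of the constant sheaf on the universal Quot scheme.

## 1. Introduction

Let $C$ be a smooth complex projective curve of genus $g\ge2$, with canonical bundle $K$, and put $h=g-1$. Cohomology has rational coefficients.

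The *class* of a coherent sheaf is its pair (rank, degree). We order $\mathbb Z^2$ lexicographically, so that the classes of sheaves are exactly the $\alpha\geq0$. Put
$$\chi((k,e),(k',e'))=ke'-k'e-kk'h,\qquad (k,e)K=(k,e+2hk).$$
Then $\chi(\alpha,\beta)=-\chi(\beta,\alpha K)$. Let $Q_\alpha(E)$ be the Quot scheme of subsheaves $F\subset E$ of class $\alpha$.

A sheaf $E$ is *very stable* if it has no nonzero nilpotent map $E\to E\otimes K$. In each class such sheaves form a dense open substack. In positive rank they are stable bundles [La1], and in rank zero they are the structure sheaves of reduced divisors. If $E$ is very stable of class $\omega=(r,d)$, then
$$\operatorname{Ext}^1(F,E/F)=\operatorname{Hom}(E/F,F\otimes K)^*=0$$
for every $F\subset E$. So for $\alpha=(k,e)$, the scheme $Q_\alpha(E)$ is empty or smooth of dimension
$$\delta=\delta(\alpha)=\chi(\alpha,\omega-\alpha)=kd-re-k(r-k)h .$$
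For $0<k<r$ it is nonempty exactly when $\delta\ge0$ [Hi]. For $0\le\delta<r$ it is the variety of maximal subbundles of rank $k$.

### Previous work

Holla [Ho] counted the points of $Q_\alpha(E)$ when $\delta=0$. For the varieties of maximal subbundles with $\delta>0$, he asked in §4 for the Chern numbers and for "what kind of objects these are". He also asked whether they are irreducible, as Oxbury [Ox] had conjectured for $k=1$. The best results I know are these.

- Popa and Roth [PR] proved irreducibility for $e\ll0$. Gangopadhyay and Sebastian [GS] computed Picard groups for $e\ll0$. The case $k=1$ is a degeneracy problem over the Jacobian, where the methods of Fulton and Lazarsfeld [FL] are available.
- Marian and Oprea [MO] computed tautological intersection numbers by virtual localization.
- The cohomology is known for trivial bundles on $\mathbb P^1$ [St] and for torsion quotients [Bi, Ri, MN]. Jindal and Lim [JL] construct operators on the homology of all Quot schemes, and describe the resulting module for torsion quotients.
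- For $r=2$, trivial determinant and $\delta=0$, Wilson [Wi] proved that the monodromy group is $S_{2^g}$, using a theorem of Ballico.

### Results

For $\alpha,\beta\ge0$, choose a very stable sheaf $B$ of class $\alpha+\beta$. The *tautological ring*
$$T(\alpha,\beta)\subset H^*(Q_\alpha(B))$$
is generated by the Künneth components of the Chern character of the universal subsheaf. It is independent of $B$, since the very stable locus is connected. Put $T(\alpha,\beta)=0$ unless $\alpha,\beta\geq0$.

Fix $\omega=(r,d)$. Call $\gamma$ *admissible* if $\gamma\ge0$ and $\gamma+\gamma K\le\omega$. Throughout we write
$$\alpha=(k,e),\quad \beta=\omega-\alpha,\quad l=r-k,\quad j=\operatorname{rk}\gamma,$$
$$x_\gamma=\chi(\gamma,\omega),\qquad t_\gamma=\chi(\alpha-\gamma,\beta-\gamma K),\qquad m_\gamma=\delta-t_\gamma .$$
For $r>0$, let $\Gamma$ be the finite set of admissible $\gamma$ with $|x_\gamma|\le j^2h$. Its only element of rank zero is $0$.

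**Theorem A.** *Let $E$ be a very stable bundle of class $\omega$, with $r>0$. For each $\gamma\in\Gamma$ there is a Hodge substructure $V_\gamma(E)$ of the middle cohomology of $Q_\gamma(E)$, with $V_0(E)=\mathbb Q$, such that for all $\alpha$ and $i$*
$$H^i(Q_\alpha(E))\cong\bigoplus_{\gamma\in\Gamma}V_\gamma(E)\otimes T^{\,i-m_\gamma}(\alpha-\gamma,\beta-\gamma K)\big(\chi(\gamma,\alpha-\gamma)\big).$$
*The last bracket is a Tate twist. The isomorphism respects Hodge structures and the monodromy over the very stable locus, which acts trivially on the rings $T$. The nonzero $V_\gamma$ are absolutely irreducible and pairwise nonisomorphic monodromy representations.*

Thus finitely many irreducible pieces account for the cohomology of all the Quot schemes of $E$. The multiplicity space of each nontrivial piece is the tautological ring of a Quot scheme of a sheaf of smaller rank.

**Theorem B.** *Let $E$ be very stable and $0<k<r$.*

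1. *If $\delta>0$, then $Q_\alpha(E)$ is irreducible. Moreover, $Q_\alpha(E')$ is connected for every sheaf $E'$ of class $\omega$.*
2. *Suppose $k\le l$ and $\delta\ge0$. Put $\lambda=\delta$ if $k=1$, and otherwise*
$$\lambda=\min\Big\{\delta,\ \tfrac2r\big(\delta+(k-1)lh\big)\Big\}\ \ge\ \min\{\delta,2g-2\}.$$
*The pullback $H^i(\mathrm{Bun}_\alpha)\to H^i(Q_\alpha(E))$ from the stack of bundles of class $\alpha$ is bijective for $i<\lambda$ and injective for $i\le\lambda$.*
3. *If $\delta=0$, the monodromy group of the finite set $Q_\alpha(E)$, as $E$ varies on the fixed curve $C$, is the full symmetric group.*

The bound in (2) is sharp; see §7.

For a graded Hodge structure $M$, put $[M]=\sum\dim M^{p,q}u^pv^q$. Let $z=(uv)^{1/2}$ and give $u,v,z$ degree one. Define
$$\zeta(s)=\frac{(1+us)^g(1+vs)^g}{(1-s)(1-uvs)},\qquad \Pi_k=\frac{(1+u)^g(1+v)^g}{1-uv}\prod_{i=1}^{k-1}\zeta(z^{2i}).$$
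Then $\Pi_k=[H^*(\mathrm{Bun}_\alpha)]$ for $k>0$, by [AB, EK]. Put $\tau(\alpha,\beta)=z^{-\chi(\alpha,\beta)}[T(\alpha,\beta)]$.

**Theorem C.** *Each $\tau(\alpha,\beta)$ is invariant under $(u,v)\mapsto(u^{-1},v^{-1})$. For each admissible $\gamma$ of positive rank there is a series $\psi_\gamma$, independent of $\alpha$, whose terms have degree at least $\max\{1,|x_\gamma|-j^2h\}$, such that for $k,l>0$*
$$z^{-\delta}\,\Pi_k=\tau(\alpha,\beta)+\sum_{\operatorname{rk}\gamma>0}\psi_\gamma\,\tau(\alpha-\gamma,\beta-\gamma K).\tag{1}$$
*These conditions and the initial values in §6.2 determine every $\tau(\alpha,\beta)$ by a finite recursion. Together with Theorem A and the formula (6) for the Chern numbers, they determine all Hodge numbers of all $V_\gamma(E)$ and all $Q_\alpha(E)$.*

To my knowledge, Theorems A and C are new, as is Theorem B outside the special cases listed above. Formula (6) is a direct application of the method of [MO]. The Hodge numbers are obtained by a recursion of Kazhdan–Lusztig type; I do not give a closed formula.

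All three theorems follow from Theorem D below, which decomposes Laumon's Eisenstein sheaves [La2] for maximal parabolic subgroups and trivial coefficients. For Eisenstein sheaves in genus one see [Hen]. The preprint [ES] relates them to the nilpotent cone conditionally on a conjecture.

The form of Theorem D was suggested by Nakajima's treatment of quiver Grassmannians [Na]. We replace his Fourier transform by a convolution argument in the style of Springer theory [CG] and a Morse-theoretic calculation.

## 2. The universal Quot scheme

In §§2–5, $\omega\geq0$ is arbitrary. Let $\mathcal M_\omega$ be the stack of coherent sheaves of class $\omega$. It is smooth and irreducible, of dimension $-\chi(\omega,\omega)$.

For $0\le\gamma\le\alpha\le\omega$, let $Y_\alpha$ be the stack of pairs $F\subset E$, and let $W_{\gamma\alpha}$ be the stack of flags $G\subset F\subset E$. Here $G,F,E$ have classes $\gamma,\alpha,\omega$. Put
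$$p:Y_\alpha\to\mathcal M_\omega,\qquad \mathcal E_\alpha=Rp_*\mathbb Q[\dim Y_\alpha],\qquad \mathcal H_\alpha=\bigoplus_i{}^pH^i(\mathcal E_\alpha),\qquad R_\alpha=H^*(Y_\alpha).$$
Morphisms between the $\mathcal H_\alpha$ are not required to preserve the grading.

We work over a quasi-compact open substack $U\subset\mathcal M_\omega$, enlarged when necessary. It is the quotient of a smooth variety by some $GL_N$. Sheaves, Hodge modules and homology are understood equivariantly, and in any bounded range of degrees are computed on finite-dimensional Borel constructions [BL]. The multiplicity of a simple perverse sheaf $P$ in $\mathcal H_\alpha$ can be read off on any $U$ with $P|_U\neq0$.

We use the following standard facts.

**(F1)** The stack of filtered sheaves with successive quotients of classes $\eta_1,\dots,\eta_n$, starting from the subsheaf, is a tower of vector bundle stacks over $\prod\mathcal M_{\eta_a}$ [GHS, §3]. It is smooth and irreducible. It is projective over $\mathcal M_{\sum\eta_a}$, and the difference of dimensions is $\sum_{a<b}\chi(\eta_a,\eta_b)$.

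**(F2)** The ring $H^*(\mathcal M_\eta)$ is generated by the Künneth components of the Chern character of the universal sheaf [He]. Hence the cohomology of any such tower is generated by tautological classes.

**(F3)** Over $U$, the complex $\mathcal E_\alpha$ is the sum of its shifted perverse cohomology sheaves. These are semisimple, underlie pure Hodge modules, and satisfy relative hard Lefschetz [Sa]. Up to regrading and twist,
$$\operatorname{Ext}^*_U(\mathcal E_\alpha,\mathcal E_{\alpha'})=H^{BM}_*(Y_\alpha\times_UY_{\alpha'}),$$
and composition is convolution [CG, §8.6].

**(F4)** The weights of $H_i^{BM}(X)$ are at least $-i$. Put $H^{\rm pure}(X)=\bigoplus_iW_{-i}H_i^{BM}(X)$. For $X'\subset X$ closed, the sequence
$$H^{\rm pure}(X')\to H^{\rm pure}(X)\to H^{\rm pure}(X\setminus X')\to0$$
is exact. In particular, tautological classes span the pure homology of a quasi-compact open substack of a tower as in (F2).

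By (F3), taking perverse cohomology maps $H_i^{BM}(Y_\alpha\times_UY_{\alpha'})$ onto the corresponding graded piece of $\operatorname{Hom}(\mathcal H_\alpha,\mathcal H_{\alpha'})$. This is a morphism of mixed Hodge structures. Its target is pure of weight $-i$, by decomposition by supports and the theorem of the fixed part. Strictness therefore gives a surjection
$$H^{\rm pure}(Y_\alpha\times_UY_{\alpha'})\twoheadrightarrow\operatorname{Hom}_U(\mathcal H_\alpha,\mathcal H_{\alpha'}).\tag{2}$$

The ring $R_\alpha$ acts on $\mathcal H_\alpha$. Pullback and pushforward through $W_{\gamma\alpha}$ define operators
$$\rho^+:\mathcal H_\gamma\to\mathcal H_\alpha,\qquad \rho^-:\mathcal H_\alpha\to\mathcal H_\gamma,$$
which are the identity when $\gamma=\alpha$. Both have degree $-t_\gamma$, because (F1) gives
$$2\dim W_{\gamma\alpha}-\dim Y_\gamma-\dim Y_\alpha=\chi(\alpha-\gamma,\beta)+\chi(\gamma,\alpha-\gamma)=t_\gamma.\tag{3}$$

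For admissible $\gamma$, choose any sheaf $G$ of class $\gamma$ and a very stable sheaf $B$ of class $\omega-\gamma-\gamma K$. Define
$$Q_{\alpha-\gamma}(B)\to Y_\alpha,\qquad A\longmapsto\big(G\oplus A\subset G\oplus B\oplus(G\otimes K)\big).\tag{4}$$
By (F2), pullback along (4) makes $T(\alpha-\gamma,\beta-\gamma K)$ a quotient of $R_\alpha$.

**Theorem D.** *For each admissible $\gamma$ there is an absolutely simple perverse sheaf $P_\gamma$ on $\mathcal M_\omega$, underlying a Hodge submodule of ${}^pH^0(\mathcal E_\gamma)$. The $P_\gamma$ are pairwise nonisomorphic, and $P_0$ is the shifted constant sheaf. For every $\alpha$, the maps $\theta\rho^+$, with $\theta\in R_\alpha$, induce an isomorphism*
$$\bigoplus_\gamma T(\alpha-\gamma,\beta-\gamma K)\otimes P_\gamma\ \xrightarrow{\ \sim\ }\ \mathcal H_\alpha .$$
*The sum is locally finite, and $T^i\otimes P_\gamma$ lands in degree $i-t_\gamma$. After the summand $\gamma$ is twisted by $\chi(\gamma,\alpha-\gamma)$, this is an isomorphism of Hodge modules.*

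## 3. All morphisms come from correspondences

Below, $\theta,\theta',\theta''$ denote elements of the appropriate rings $R$.

**Lemma 3.1.** *Over $U$, every morphism $\mathcal H_\alpha\to\mathcal H_{\alpha'}$ is a sum of composites $\theta'\rho^+\theta''\rho^-\theta$ passing through sheaves $\mathcal H_\gamma$ with $\gamma\le\alpha,\alpha'$. It is also a sum of composites $\theta'\rho^-\theta''\rho^+\theta$ passing through sheaves $\mathcal H_\sigma$ with $\sigma\ge\alpha,\alpha'$.*

*Proof.* Let $Z=Y_\alpha\times_UY_{\alpha'}$, with points $(F,F'\subset E)$. Stratify it by the class $\gamma$ of $F\cap F'$. There are finitely many strata $Z_\gamma$. Each union $Z_{\ge\gamma}$ is closed, by semicontinuity of the Hilbert polynomial of $E/(F+F')$.

Put $\eta=\alpha-\gamma$, $\eta'=\alpha'-\gamma$, $\sigma=\gamma+\eta+\eta'$ and $\nu=\omega-\sigma$. Over $U$, the stack $W_{\gamma\alpha}\times_{Y_\gamma}W_{\gamma\alpha'}$ maps properly to $Z_{\ge\gamma}$. The preimage $Z^\circ$ of $Z_\gamma$ is the open substack where
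$$F/G\oplus F'/G\to E/G$$
is injective. It maps homeomorphically to $Z_\gamma$.

Equivalently, $Z^\circ$ parametrizes flags $G\subset H\subset E$ together with a splitting of $H/G$ into sheaves of classes $\eta$ and $\eta'$. It is therefore open in a tower of vector bundle stacks over $\mathcal M_\gamma\times\mathcal M_\eta\times\mathcal M_{\eta'}\times\mathcal M_\nu$. In particular it is smooth, and
$$\dim Z^\circ-\dim U=\chi(\gamma,\eta+\eta'+\nu)+\chi(\eta,\eta'+\nu)+\chi(\eta',\eta+\nu).$$
By (F1), this says that $Z^\circ$ has the expected dimension $\dim W_{\gamma\alpha}+\dim W_{\gamma\alpha'}-\dim Y_\gamma$.

The convolution class of $\theta'\rho^+\theta''\rho^-\theta$ thus comes from a pure class on $Z_{\ge\gamma}$ whose restriction to $Z_\gamma$ is $\pm\theta\theta'\theta''\cap[Z^\circ]$. These restrictions span $H^{\rm pure}(Z_\gamma)$ by (F4). By induction over the strata, the convolution classes span $H^{\rm pure}(Z)$. Now apply (2).

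For the second statement, use $W_{\alpha\sigma}\times_{Y_\sigma}W_{\alpha'\sigma}$, which parametrizes $F,F'\subset H\subset E$. It also maps properly to $Z_{\ge\gamma}$. The preimage of $Z_\gamma$ is the open substack where $F+F'=H$, which is again $Z^\circ$. The expected dimension relative to $U$ is now $\chi(\sigma,\nu)+\chi(\alpha,\eta')+\chi(\alpha',\eta)$. This is the same number as before, so the same argument applies. ∎

For a simple perverse sheaf $P$, let $I(P)$ be the set of $\alpha$ such that $P$ occurs in $\mathcal H_\alpha$.

**Lemma 3.2.** *For each $\alpha$ there is at most one simple $P$ with $\min I(P)=\alpha$. Such a $P$ is absolutely simple. It occurs in $\mathcal H_\alpha$ exactly once, in degree zero, and is killed by $R_\alpha^{>0}$. The same statements hold with $\max$ in place of $\min$.*

*Proof.* Let $\mathcal N\subset\mathcal H_\alpha|_U$ be the sum of the isotypic components of all such $P$, and suppose $\mathcal N\ne0$. Any endomorphism of $\mathcal H_\alpha$ passing through $\mathcal H_\gamma$ with $\gamma<\alpha$ vanishes on $\mathcal N$. By Lemma 3.1, the map $R_\alpha\to\operatorname{End}(\mathcal N)$ is surjective.

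The image of $R_\alpha^{>0}$ is a nilpotent ideal, since the grading is bounded. The algebra $\operatorname{End}(\mathcal N)$ is semisimple, so this ideal is zero and $\operatorname{End}(\mathcal N)=\mathbb Q$. Thus $\mathcal N$ is absolutely simple. It lies in a single degree, which is zero by relative hard Lefschetz.

For $\max$, use the second statement of Lemma 3.1. ∎

The lexicographic order has infinite descending chains, so the next lemma needs proof.

**Lemma 3.3.** *If $I(P)$ is nonempty, it has a minimum and a maximum.*

*Proof.* Choose $U$ with $P|_U\ne0$. The degrees of subsheaves of sheaves in $U$ are bounded above, so the maximum exists.

Choose an irrational number $\mu\ll0$ such that $\operatorname{Ext}^1(A,E)=0$ whenever $E\in U$ and $A$ is a bundle with $\mu_{\max}(A)<\mu$. We claim that if $k>0$ and $e<k\mu$, then every constituent of $\mathcal H_\alpha|_U$ occurs in some $\mathcal H_\gamma$ with $\operatorname{rk}\gamma<k$. The claim bounds from below the degrees of the elements of least rank in $I(P)$, and so gives the minimum.

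For $F$ of class $\alpha$, let $G\subset F$ maximize $\deg G-\mu\operatorname{rk}G$. This $G$ is a term of the Harder–Narasimhan filtration and is the only subsheaf of $F$ of its class. The quotient $A=F/G$ is a nonzero bundle with $\mu_{\max}(A)<\mu$. In particular $\operatorname{rk}G<k$.

Stratify $Y_\alpha|_U$ by the class $\gamma$ of $G$. Order the finitely many strata by the upper semicontinuous function $\deg\gamma-\mu\operatorname{rk}\gamma$. Then $W_{\gamma\alpha}$ maps into the union of the stratum $\gamma$ and the higher strata. The preimage of the stratum $\gamma$ is an open substack $W^\circ$, which maps homeomorphically onto it.

Since $\operatorname{Ext}^1(A,E/G)=0$, the stack $W^\circ$ is open in the vector bundle with fibre $\operatorname{Hom}(A,E/G)$ over
$$Y_\gamma|_U\times\{A\in\mathcal M_{\alpha-\gamma}:\mu_{\max}(A)<\mu\}.$$
By (F4) and the Künneth formula, $H^{\rm pure}(W^\circ\times_UY_\alpha)$ is spanned by pullbacks of classes $c\in H^{\rm pure}(Y_\gamma\times_UY_\alpha)$, multiplied by tautological classes of $A$. Since $\operatorname{ch}A=\operatorname{ch}F-\operatorname{ch}G$, these are restrictions of sums of convolution classes $\theta\rho^+\theta'c$.

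Induction over the strata and (2) show that the identity of $\mathcal H_\alpha|_U$ is a sum of morphisms passing through sheaves $\mathcal H_\gamma$ with $\operatorname{rk}\gamma<k$. This proves the claim. ∎

## 4. A Morse-theoretic calculation

Let $S\to\mathcal M_\omega$ be a smooth chart, and let $s\in S$ represent $E$. In this section we pull all spaces back to $S$ without changing notation. Serre duality and the Kodaira–Spencer map give an inclusion $\operatorname{Hom}(E,E\otimes K)\subset T^*_sS$.

For $\xi\in T_s^*S$, let $\Sigma_\alpha(\xi)$ be the zero scheme of the section $dp^*\xi$ of $\Omega_{Y_\alpha}|_{p^{-1}(s)}$. The next lemma is a scheme-theoretic form of Laumon's description of the characteristic directions [La1, La2].

**Lemma 4.1.** *If $\Sigma_\alpha(\xi)$ is nonempty, then $\xi$ is a map $\varphi:E\to E\otimes K$ with $\varphi^2=0$. For any such $\varphi$, put $G=\operatorname{im}\varphi\otimes K^{-1}$ and $B=\ker\varphi/G$, and let $\gamma$ be the class of $G$. Then $\Sigma_\alpha(\varphi)=Q_{\alpha-\gamma}(B)$ as schemes.*

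*Proof.* The relative tangent complex of $p$ is $R\mathrm{Hom}(F,E/F)$, taken along $C$. It gives an exact sequence
$$TY_\alpha\to p^*TS\to\mathcal Ext^1(F,E/F)\to0,$$
compatible with base change.

On a family of points of $p^{-1}(s)$, the section $dp^*\xi$ vanishes exactly when $\xi$ factors through the last term. By relative Serre duality, this means that $\xi$ is a composite
$$E\to E/F\to F\otimes K\to E\otimes K.$$
Equivalently, $\xi=\varphi$ and $G\subset F\subset\ker\varphi$ in the family. Such families are exactly the families of points $F/G$ of $Q_{\alpha-\gamma}(B)$. ∎

Now fix an admissible $\gamma$. Take $E=G\oplus B\oplus(G\otimes K)$ as in (4). Let $\varphi$ be the projection onto the last summand, followed by the inclusion $G\otimes K\subset E\otimes K$.

Then $\Sigma=\Sigma_\alpha(\varphi)=Q_{\alpha-\gamma}(B)$, embedded by (4). It is empty or smooth and projective of dimension $t=t_\gamma$. It is empty for $\alpha<\gamma$, and is a single point $y_0$ for $\alpha=\gamma$.

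For a holomorphic function $f$ near $s$ with $f(s)=0$ and $df(s)=\varphi$, put
$$\Phi(\mathcal K)=\big(R\Gamma_{\{\operatorname{Re}f\ge0\}}\mathcal K\big)_s .$$
This is the stalk at $s$ of the vanishing cycle functor. That functor is exact for the perverse $t$-structure and commutes with proper direct image [KS, Chapters VIII and X].

**Proposition 4.2.** *Given $\alpha\ge\gamma$, one can choose $f$ so that the following hold.*

1. *$\Phi(\mathcal H_{\gamma'})=0$ for $\gamma'<\gamma$, $\Phi(\mathcal H_\gamma)=\mathbb Q$, and $\Phi(\mathcal H_\alpha)\cong H^*(\Sigma)[t]$ as a graded $R_\alpha$-module.*
2. *For $\theta\in R_\alpha$, the endomorphism $\Phi(\rho^-\theta\rho^+)$ of $\mathbb Q$ is $\pm\int_\Sigma\theta$, with a sign independent of $\theta$.*

*Proof.* **Step 1: the normal bundle $N$ of $\Sigma$ in $Y_\alpha$ has trivial determinant.** Let $A\subset B$ be the universal subsheaf on $\Sigma$. In the $K$-theory of $\Sigma$, modulo trivial bundles,
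$$\begin{aligned}
N&=R\mathrm{Hom}\big(G\oplus A,\ B/A\oplus (G\otimes K)\big)-R\mathrm{Hom}(A,B/A)\\
&=R\mathrm{Hom}(G,B/A)+R\mathrm{Hom}(A,G\otimes K)\\
&=-R\mathrm{Hom}(G,A)-R\mathrm{Hom}(G,A)^\vee .
\end{aligned}$$
Hence $\det N\cong\mathcal O_\Sigma$.

**Step 2: a general $f$ is Morse–Bott along $\Sigma$.** Let $y\in\Sigma$. By the definition of the scheme $\Sigma$,
$$T_y\Sigma=\ker dp\cap\ker\operatorname{Hess}_y(f\circ p).$$
Choose the quadratic part of $f$ so that this Hessian has the largest possible rank. Its kernel then lies in $\ker dp$. Indeed, if a kernel vector $w$ had $dp(w)\neq0$, adding to $f$ a small quadratic form that is nonzero on $dp(w)$ would raise the rank. So the Hessian is nondegenerate on $N_y$.

A general $f$ has this property at $y_0\in Y_\gamma$ and at one point of each component of $\Sigma$. The discriminant of the Hessian on $N$ is a section of $(\det N)^{-2}\cong\mathcal O_\Sigma$. Since $\Sigma$ is projective, the discriminant is locally constant. It is therefore nowhere zero, and it has a global square root.

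By the Morse–Bott lemma, near each $y\in\Sigma$ we can write
$$f\circ p=z_1^2+\dots+z_c^2,\qquad \Sigma=\{z_1=\dots=z_c=0\},\qquad c=\dim Y_\alpha-t.$$
The vanishing cycles of $\mathbb Q$ form a rank one local system on $\Sigma$, in degree $c$. It is the orientation system of the real subspace $\mathbb R^c$, and the square root of the discriminant trivializes it. Thus $\Phi(\mathcal E_\alpha)=H^*(\Sigma)[t]$.

Since $p$ is proper, we may shrink $S$ so that $\Sigma$ is the whole critical locus. The vanishing cycles of $\mathcal E_\alpha$ are then supported at $s$, so exactness gives $\Phi({}^pH^i\mathcal E_\alpha)=H^i\Phi(\mathcal E_\alpha)$. The same reasoning applies to $\gamma$. For $\gamma'<\gamma$ there are no critical points near the fibre over $s$. This proves (1), and also (2) when $\Sigma$ is empty.

**Step 3: the operators.** Both $\rho^\pm$ have degree $-t$. So there are locally constant functions $\epsilon^\pm$ on $\Sigma$ with
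$$\Phi(\rho^+)(1)=\epsilon^+,\qquad \Phi(\rho^-)(a)=\int_\Sigma\epsilon^-a.$$
We must show that $\epsilon^+\epsilon^-$ is a constant sign.

Fix $y\in\Sigma$. In Morse coordinates, let $D\subset Y_\gamma$ be a small real disc at $y_0$, of real dimension $\dim Y_\gamma$. Let $D'\subset Y_\alpha$ be a small disc in $\mathbb R^c\times\{y\}$. Orient them using the trivializations from Step 2, and transport the orientations to $iD$ and $iD'$. Away from the centres, $f$ is positive on $D$ and $D'$, and negative on $iD$ and $iD'$.

The disc $D$ represents the generator of $\Phi(\mathcal E_\gamma)$, and $D'$ represents the class of the point $y$ in $H^{2t}(\Sigma)$. The stalks of the vanishing cycle sheaves at $y_0$ and $y$ are computed by restriction to $iD$ and $iD'$. Hence, up to signs depending only on dimensions,
$$\epsilon^+(y)=W\cdot(D\times iD'),\qquad \epsilon^-(y)=W\cdot(iD\times D').$$
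These are intersection numbers in $Y_\gamma\times Y_\alpha$ with the complex submanifold $W=W_{\gamma\alpha}$. The dimensions are complementary by (3).

The two pullbacks of $f$ agree on $W$. Comparing signs shows that $W$ meets $D\times iD'$ only at $(y_0,y)$. This point does lie on $W$, since $G\subset G\oplus A$.

The two Hessians also agree on the tangent space of $W$ at this point. The first is positive definite on $TD$, and the second is negative definite on $T(iD')$. So $TW\cap T(D\times iD')=0$. The intersection is transverse, and $\epsilon^+(y)=\pm1$. The same argument applies to $iD\times D'$.

Finally, multiplication by $i$ on the ambient tangent space preserves its orientation and the oriented subspace $TW$. It carries $T(D\times iD')$ to $T(iD\times D')$, changing the orientation by $(-1)^c$. The two intersection numbers therefore differ by a sign independent of $y$. This proves (2). ∎

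## 5. Proofs of Theorems D and A

**Construction of $P_\gamma$.** Let $\gamma$ be admissible. By Proposition 4.2(1), exactly one simple summand $P_\gamma$ of $\mathcal H_\gamma$ has $\Phi(P_\gamma)\ne0$, and it occurs in no $\mathcal H_{\gamma'}$ with $\gamma'<\gamma$. Thus $\min I(P_\gamma)=\gamma$, so different $\gamma$ give different sheaves. By Lemma 3.2, $P_\gamma$ is independent of all choices, is absolutely simple, and lies in degree zero. Since $Y_0=\mathcal M_\omega$, the sheaf $P_0$ is constant.

By Lemma 3.1, $P_\gamma$ is the common kernel of the operators $\rho^-\theta$ from $\mathcal H_\gamma$ to lower classes. It therefore underlies a Hodge submodule.

**Multiplicities.** Let $\alpha\geq\gamma$, and let $\iota:P_\gamma\to\mathcal H_\gamma$ and $\pi:\mathcal H_\gamma\to P_\gamma$ be the inclusion and projection. By Lemmas 3.1 and 3.2,
$$\operatorname{Hom}(P_\gamma,\mathcal H_\alpha)=\{\theta\rho^+\iota:\theta\in R_\alpha\},\qquad \operatorname{Hom}(\mathcal H_\alpha,P_\gamma)=\{\pi\rho^-\theta':\theta'\in R_\alpha\}.$$
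By semisimplicity, composition is a perfect pairing between these spaces, with values in $\operatorname{End}(P_\gamma)=\mathbb Q$. We evaluate it by applying $\Phi$. Proposition 4.2(2) gives
$$\pi\rho^-\theta'\theta\rho^+\iota=\pm\int_{Q_{\alpha-\gamma}(B)}\theta'\theta .$$
So $\operatorname{Hom}(P_\gamma,\mathcal H_\alpha)$ is the quotient of $T(\alpha-\gamma,\beta-\gamma K)$ by the radical of its Poincaré pairing.

This radical is always zero. To see this, take $\gamma=0$. If $\theta$ restricts to an element of the radical of $T(\alpha,\beta)$, then $\theta\rho^+\iota=0$. The stalk of this morphism at a very stable $B$ is the class $\theta|_{Q_\alpha(B)}$, so that class vanishes. Since $\omega$ was arbitrary, every ring $T$ satisfies Poincaré duality.

The map in Theorem D is therefore an isomorphism onto the sum of the $P_\gamma$-isotypic components. It is built from cup products, pullbacks and Gysin maps, so it respects Hodge modules with the stated twist.

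**There are no other summands.** Let $P$ be a simple constituent of some $\mathcal H_\alpha$. By Lemma 3.3, $I(P)$ has a minimum $\alpha_-$ and a maximum $\alpha_+$. If $\alpha_-$ is admissible, then $P=P_{\alpha_-}$ by Lemma 3.2.

Otherwise, because the order is total,
$$\omega<\alpha_-+\alpha_-K\le\alpha_++\alpha_+K.$$
Define $\gamma\geq0$ by $\gamma K=\omega-\alpha_+$. Then $\gamma<\alpha_+$, so $\gamma$ is admissible. The multiplicity space of $P_\gamma$ in $\mathcal H_{\alpha_+}$ is $T(\alpha_+-\gamma,0)=\mathbb Q$, and its multiplicity in every higher class is zero. Thus $\max I(P_\gamma)=\alpha_+$, and Lemma 3.2 gives $P=P_\gamma$. This proves Theorem D. ∎

**Proof of Theorem A.** Over the very stable locus each map $p$ is smooth and projective. So $P_\gamma$ restricts there to a shifted local system $V_\gamma$, which is zero or absolutely irreducible. The nonzero $V_\gamma$ are pairwise nonisomorphic, because $P_\gamma$ is then the intermediate extension of $V_\gamma$.

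By Theorem D, $P_\gamma$ occurs in degree zero in both $\mathcal H_\gamma$ and $\mathcal H_{\omega-\gamma K}$. We have
$$\delta(\gamma)=j^2h+x_\gamma,\qquad\delta(\omega-\gamma K)=j^2h-x_\gamma.\tag{5}$$
If $V_\gamma\ne0$, both of these Quot schemes of $E$ are nonempty. Both numbers are then nonnegative, so $\gamma\in\Gamma$. Now take the stalk of Theorem D at $E$. ∎

## 6. Hodge numbers: proof of Theorem C

### 6.1 The identity (1)

The symmetry of $\tau$ is the Poincaré duality proved in §5.

First consider torsion quotients. If $k>0$ and $\beta=(0,n)$, only $\gamma=0$ contributes to Theorem A, so the cohomology is tautological. Its Hodge polynomial $c_{k,n}$ is known [Bi, Ri]:
$$\sum_{n\ge0}c_{k,n}s^n=\prod_{i=0}^{k-1}\zeta(z^{2i}s).$$

Now let $k,l>0$, and let $Y^\circ_\alpha$ be the preimage of $\mathrm{Bun}_\omega$ in $Y_\alpha$. Stratify it by the length $n$ of the torsion of $E/F$. Replacing $F$ by its saturation maps the $n$-th stratum to a vector bundle stack over $\mathrm{Bun}_{\alpha+(0,n)}\times\mathrm{Bun}_{\beta-(0,n)}$. The fibres are the Quot schemes of length $n$ quotients of a rank $k$ bundle.

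This stratum has codimension $nr-nk=nl$. By Leray–Hirsch its cohomology is pure, with Hodge series $\Pi_k\Pi_lc_{k,n}$. The Gysin sequences therefore split, $H^*(Y^\circ_\alpha)$ is pure, and
$$[H^*(Y_\alpha^\circ)]=\Pi_k\Pi_l\prod_{i=0}^{k-1}\zeta(z^{2(l+i)})=\Pi_k\Pi_r .$$

Let $\gamma$ be admissible of positive rank. The cohomology of $P_\gamma$ on $\mathrm{Bun}_\omega$ is, up to a shift, a direct summand $M_\gamma$ of $H^*(Y_\gamma^\circ)$. Put
$$\psi_\gamma=z^{-\delta(\gamma)}[M_\gamma]/\Pi_r .$$
The degree $i$ part of $\psi_\gamma\Pi_r$ is the Hodge polynomial, suitably twisted, of $H^{i-\dim\mathcal M_\omega}(\mathrm{Bun}_\omega,P_\gamma)$.

This group vanishes for $i<0$ by perversity. For $i=0$ it is $\operatorname{Hom}(P_0,P_\gamma)=0$. Since $P_\gamma$ is a summand of both $\mathcal E_\gamma$ and $\mathcal E_{\omega-\gamma K}$, the group also vanishes for $i<-\delta(\gamma)$ and for $i<-\delta(\omega-\gamma K)$. By (5), all terms of $\psi_\gamma$ have degree at least $\max\{1,|x_\gamma|-j^2h\}$.

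If $\gamma\neq0$ has rank zero, then $P_\gamma$ vanishes on $\mathrm{Bun}_\omega$, since a bundle has no torsion subsheaf. Taking cohomology in Theorem D over $\mathrm{Bun}_\omega$ and dividing by $\Pi_r$ now gives (1).

Each degree of this calculation takes place on a sufficiently large $U$. This is because $Y_\alpha^\circ$ has quasi-compact open substacks whose complements have arbitrarily large codimension.

### 6.2 The recursion

For $\alpha,\beta\ge0$ with one rank equal to zero, the initial values are:

- $\tau(\alpha,\beta)=1$ if $\alpha=0$, or if both ranks are zero;
- $\tau(\alpha,\beta)=0$ if $\alpha\ne0$ has rank zero and $\beta$ has positive rank;
- $\tau((k,e),(0,n))=z^{-kn}c_{k,n}$ if $k>0$.

Use induction on $r$ and, for fixed $\omega$, induction on $k$. Every $\tau$ under the sum in (1) has total rank less than $r$, and so is known.

Suppose $k\le l$. The terms of (1) with $j<k$ are known by induction. In the terms with $j=k$ the factor $\tau$ is $0$ or $1$, so these terms have positive degree. Thus (1) determines the part of $\tau(\alpha,\beta)$ of degree at most zero, and symmetry determines the rest. If $k<l$, the only nonzero term with $j=k$ is $\psi_\alpha$, which is then determined as well.

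Suppose $k>l$. Every term has $j\le l<r/2$, so all the required $\psi_\gamma$ are known, and (1) gives $\tau(\alpha,\beta)$.

Each coefficient involves finitely many terms. Indeed, the term $\gamma$ starts in degree at least $|x_\gamma|-j^2h-t_\gamma$. For fixed $j$, formula (7) below shows that $t_\gamma$ is an affine function of $x_\gamma$, with slope of absolute value $|l-k|/r<1$.

### 6.3 Chern numbers

Let $s(x)=x+O(x^2)$ be a power series. Choose integers $d_1,\dots,d_r$ with sum $d$, and indeterminates $w_1,\dots,w_r$. For $1\le a\le k$, put
$$\Lambda_a=\prod_{i=1}^rs(y_a+w_i)\prod_{b\ne a}\frac{s(y_b-y_a)}{s(y_a-y_b)},\qquad \Delta=\det\Big(\frac{\partial\log\Lambda_a}{\partial y_b}\Big).$$

**Proposition 6.1.** *If $\xi_1,\dots,\xi_\delta$ are the Chern roots of $Q_\alpha(E)$, then $\int\prod_i\xi_i/s(\xi_i)$ is the value at $w=0$ of the power series*
$$\sum_{\substack{i_1<\dots<i_k\\ e_1+\dots+e_k=e,\ \ e_a\le d_{i_a}}}\ \operatorname*{Res}_{y_a=-w_{i_a}}\ \Delta^g\prod_a\Lambda_a^{e_a}\prod_{a,i}s(y_a+w_i)^{h-d_i}\prod_{a\ne b}s(y_a-y_b)^{-h}\,dy_1\cdots dy_k .\tag{6}$$
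*As $s$ varies, these numbers determine all Chern numbers.*

*Proof.* We follow [MO]. The integral is a virtual intersection number for the obstruction theory $R\mathrm{Hom}(F,E/F)$, so it is invariant under deformation of $E$. Deform $E$ to $\bigoplus L_i$ with $\deg L_i=d_i$, and apply virtual localization [GP] with torus weights $w_i$.

The fixed loci parametrize subsheaves $\bigoplus_aF_a$, with $F_a\subset L_{i_a}$ of degree $e_a$. They are the products $\prod_aC^{(n_a)}$ of symmetric powers, where $n_a=d_{i_a}-e_a$. Let $x_a$ be the class of the divisors containing a fixed point, and put $y_a=x_a-w_{i_a}$. Let $\vartheta_a$ and $\vartheta_{ab}$ be the pullbacks to $\operatorname{Jac}(C)^k$ of the theta class $\vartheta$ by the projections and the difference maps.

By Grothendieck–Riemann–Roch,
$$\operatorname{ch}R\mathrm{Hom}(F_a,L_i)=\exp(y_a+w_i)\,(d_i-e_a-h-\vartheta_a),$$
$$\operatorname{ch}R\mathrm{Hom}(F_a,F_b)=\exp(y_a-y_b)\,(e_b-e_a-h-\vartheta_{ab}).$$
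On a class with Chern character $\exp(y)(m-\vartheta)$, the multiplicative class defined by $s$ takes the value $s(y)^m\exp(-\vartheta s'(y)/s(y))$. Poincaré's formula can be written as
$$\int_{C^{(n)}}\Psi=\operatorname*{Res}_{x=0}\int_{\operatorname{Jac}(C)}\Psi\,x^{h-n}\exp(\vartheta/x)\,dx.$$
The factor $x^{h-n}\exp(\vartheta/x)$ cancels the numerator of the class $\prod\xi/s(\xi)$ of $TC^{(n)}$.

What remains is the product of powers of $s$ in (6), multiplied by
$$\int_{\operatorname{Jac}(C)^k}\exp\Big(\sum_{a,i}\vartheta_a\frac{s'}s(y_a+w_i)-\sum_{a\ne b}\vartheta_{ab}\frac{s'}s(y_a-y_b)\Big).$$
In a symplectic basis of $H^1(C)$, this integral is a product of $g$ copies of the determinant $\Delta$. ∎

### 6.4 The remaining Hodge numbers

Take
$$s(x)=\frac{1-\exp(-(1+u)x)}{1+u\exp(-(1+u)x)}.$$
By Hirzebruch–Riemann–Roch, (6) then computes $[H^*(Q_\alpha(E))]$ at $v=-1$.

Go through the finite set $\Gamma$ in increasing order. Theorem A with $\alpha=\gamma$ expresses $[H^*(Q_\gamma(E))]$ as $[V_\gamma]$ plus terms already known. So we know $[V_\gamma]$ at $v=-1$. Since $[V_\gamma]$ is homogeneous of degree $\delta(\gamma)$, this determines it. Theorem A now gives the Hodge numbers of every $Q_\alpha(E)$. This proves Theorem C. ∎

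## 7. Proof of Theorem B

By bilinearity,
$$m_\gamma=x_\gamma-2\chi(\gamma,\alpha)-j^2h,\qquad r\chi(\gamma,\alpha)=kx_\gamma-j(\delta+klh).$$
Hence
$$r\,m_\gamma=2j\delta+(l-k)x_\gamma+jh(2kl-jr).\tag{7}$$
Put $k_0=\min(k,l)$ and $k_1=\max(k,l)$. Then (7) implies
$$r\,m_\gamma\ \ge\ 2j\big(\delta+hk_1(k_0-j)\big)-|l-k|\,\big(|x_\gamma|-j^2h\big).\tag{8}$$
Only classes with $j\le k_0$ contribute to Theorem A or to (1).

**Part (1).** Suppose $\delta>0$. By (8), every contributing $\gamma\in\Gamma\setminus\{0\}$ has $m_\gamma>0$. So $H^0(Q_\alpha(E))=T^0(\alpha,\beta)=\mathbb Q$. Being smooth and connected, $Q_\alpha(E)$ is irreducible.

The proper map $p$ thus has irreducible source, normal target and connected general fibre. By Stein factorization, all its fibres are connected.

**Part (2).** Let $k\le l$, and consider $\gamma$ of positive rank with $T(\alpha-\gamma,\beta-\gamma K)\ne0$. If $j=k$, the initial values in §6.2 show that $t_\gamma=0$, so $m_\gamma=\delta\geq\lambda$. If $0<j<k$, then $j(k-j)\ge k-1$, and (8) gives
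$$m_\gamma\ge\lambda-\frac{l-k}{r}\big(|x_\gamma|-j^2h\big).$$
In particular $m_\gamma\ge\lambda$ when $\gamma\in\Gamma$. By Theorem A, $H^i(Q_\alpha(E))$ is tautological for $i<\lambda$.

Multiplying (1) by $z^\delta$ gives
$$\Pi_k-[T(\alpha,\beta)]=\sum_{\operatorname{rk}\gamma>0}\psi_\gamma\,z^{m_\gamma}\,[T(\alpha-\gamma,\beta-\gamma K)].$$
The term $\gamma$ on the right starts in degree at least $m_\gamma+\max\{1,|x_\gamma|-j^2h\}$, which exceeds $\lambda$. So the surjection $H^i(\mathrm{Bun}_\alpha)\to T^i(\alpha,\beta)$ is bijective for $i\le\lambda$.

Finally, $(k-1)l\ge r-2$ for $k\ge2$, which gives $\lambda\ge\min\{\delta,2h\}$.

**Part (3).** Let $\delta=0$. Define $\gamma_0=\alpha$ if $k<l$, and define it by $\gamma_0K=\beta$ if $k\ge l$.

*Claim. Suppose that $0<\gamma\le\alpha$, $\gamma K\le\beta$, $t_\gamma\ge0$ and $|x_\gamma|\le j^2h+1$. Then $\gamma=\gamma_0$.*

If $j=0$, then $|x_\gamma|\ge r\ge2$, which is excluded. If $0<j<k_0$, then (8) gives $rm_\gamma\ge2k_1-|l-k|>0$, contradicting $m_\gamma=-t_\gamma\le0$. So $j=k_0$.

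If $k<l$, write $\alpha-\gamma=(0,n)$. Then $t_\gamma=-n(l-k)$, so $n=0$. If $k\ge l$, write $\beta-\gamma K=(0,n)$. Then (5) gives $-nr=\delta(\omega-\gamma K)\ge-1$, so again $n=0$. This proves the claim.

We may assume that $Q_\alpha(E)$ has at least two points. By the claim and Theorem A, the permutation representation is $\mathbb Q\oplus V_{\gamma_0}$, with $V_{\gamma_0}$ nontrivial and absolutely irreducible. The monodromy group is therefore doubly transitive. It remains to find a transposition.

The map $p$ has a branch divisor. Otherwise $V_{\gamma_0}$ would extend to a local system on the smooth stack $\mathcal M_\omega$, and $P_{\gamma_0}$ would be a shifted local system. That is impossible, because $\Phi(P_{\gamma_0})\ne0$ for a function with $df\neq0$.

Work in a chart $S$. Let $s$ be a general point of a branch divisor, and let $\xi\neq0$ be conormal to the divisor at $s$. Since $Y_\alpha$ is irreducible and $p$ is generically finite, $p$ is finite over a neighbourhood of $s$. At the points of the fibre it has the local forms
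$$(z_1,z_2,\dots)\mapsto(z_1^{n_i},z_2,\dots).$$
Thus $\Sigma_\alpha(\xi)$ has length $\sum(n_i-1)>0$. By Lemma 4.1, $\xi$ is a map $\varphi$ whose image has class $\gamma K$ for some $\gamma>0$, and $\Sigma_\alpha(\xi)=Q_{\alpha-\gamma}(B)$. The class $\gamma$ is constant on a dense open subset of the divisor.

We check the hypotheses of the claim. Since $Q_{\alpha-\gamma}(B)$ is nonempty, we have $\gamma\le\alpha$ and $\gamma K\le\beta$. The images of $Y_\gamma$ and $Y_{\omega-\gamma K}$ both contain the divisor, so (5) gives $|x_\gamma|\le j^2h+1$.

To bound $t_\gamma$, consider the stack of pairs $(F\subset E,\ \varphi:E/F\to F\otimes K)$ with $\operatorname{im}\varphi$ of class $\gamma K$. A point of it consists of sheaves $G,A,A'$ of classes $\gamma$, $\alpha-\gamma$, $\beta-\gamma K$, and three extensions: $F$ of $A$ by $G$, then $E/F$ of $G\otimes K$ by $A'$, then $E$ of $E/F$ by $F$. By (F1), its dimension is
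$$-\chi(G,G)-\chi(A,A)-\chi(A',A')-\chi(A,G)-\chi(G\otimes K,A')-\chi(\beta,\alpha)=\dim\mathcal M_\omega+t_\gamma .$$
Its pullback to $S$ dominates the conormal bundle of the divisor, which has dimension $\dim S$. So $t_\gamma\ge0$.

The claim now gives $\gamma=\gamma_0$. Then $Q_{\alpha-\gamma}(B)$ parametrizes either the zero subsheaf or the whole of $B$, and is one reduced point. Hence $\sum(n_i-1)=1$, and the local monodromy is a transposition. A doubly transitive group containing a transposition is the full symmetric group. ∎

### Examples

**Line subsheaves.** For $k=1$, Theorem B(2) gives $b_i=\sum_{n\ge0}\binom{2g}{i-2n}$ for $i<\delta$. Formula (6) with $s(x)=x/(1+x)$ gives the Euler characteristic $(-1)^\delta r^g\binom{2g-2}{\delta}$. For $\delta=0$ this is the classical count $r^g$.

**Sharpness of the Lefschetz bound.** Suppose $d\equiv(r-1)h\pmod r$ and $2\le k\le l$. Let $\gamma$ be the rank one class with $\delta(\gamma)=0$, so that $\dim V_\gamma=r^g-1$. Formula (7) gives $m_\gamma=\frac2r(\delta+(k-1)lh)$. Whenever this is at most $\delta$, the representation $V_\gamma$ occurs in $H^\lambda(Q_\alpha(E))$. That group is then not tautological.

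**A fourfold of maximal subbundles.** Let $g=2$, $d=0$ and $r\ge5$. The maximal rank two subbundles have degree $-2$ and form an irreducible fourfold. The only rank one element of $\Gamma$ is $\gamma=(1,-1)$. It has $m_\gamma=3$ and, by the first example, $\dim V_\gamma=2r^2-2$. By (1) and (7), the tautological ring has dimensions $1,4,8,16$ in degrees $0$ to $3$. Therefore
$$(b_0,b_1,b_2,b_3)=(1,\ 4,\ 8,\ 2r^2+14).$$
So nontautological classes occur outside the middle degree even for varieties of maximal subbundles.
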